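\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Surface tension and the percolation threshold of finite transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(G_n)=((V_n,E_n))$ be finite connected vertex-transitive graphs converging locally to an infinite graph $H$. Easo proved that a giant percolation cluster appears in $G_n$ at $p_c(H)$, and that the transition is sharp, unless the graphs come very close to a circle at large scales. We determine the threshold with no geometric hypothesis. Sharpness and locality fail precisely when, along a subsequence, $|V_n|/\diam G_n$ diverges but is $O(\log|V_n|)$. In that regime, along a further subsequence, the graphs have a cross-section $a_n$ and select a direction in $H$. We construct a continuous surface tension $\tau$ that depends only on $H$ and this direction. The threshold is the point where $\tau(p)a_n$ overtakes $\log|V_n|$, and below it the largest cluster has $e^{(\tau(p)+o(1))a_n}\log|V_n|$ vertices. The main new ingredient is that the exponential cost of disconnecting two sets of vertices is continuous under Benjamini--Schramm convergence of arbitrary bounded-degree graphs.
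\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In Bernoulli bond percolation $\PP_p$, the edges of a graph are open independently with probability $p$, and the components of the open subgraph are called clusters. On an infinite (vertex-)transitive graph $H$, infinite clusters appear at a critical parameter $p_c(H)$. On a large finite transitive graph $G=(V,E)$, the corresponding phenomenon is the appearance of a \emph{giant} cluster, one that occupies a positive fraction of $V$. Its study on bounded-degree graphs goes back to Benjamini and to Alon, Benjamini and Stacey \cite{ABS}.

Easo \cite{Easo} considered two questions about such graphs. Is the transition \emph{sharp}, so that the largest cluster passes directly from logarithmic to linear size? Is it \emph{local}, so that it occurs near $p_c(H)$ whenever $G$ and $H$ agree on a large ball? He proved that the two questions have the same answer, and that the answer is yes unless the graphs are very close to a circle at large scales. There are exceptions, such as the tori $\Z_m\times\Z_{2^m}$. His theorem leaves open which graphs are exceptional and where their threshold lies. We answer both of these questions. In particular, we show that the threshold of the exceptional graphs is still determined by the local limit, once that limit is supplemented by a direction and a single number.

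\subsection{Surface tension}

Think of an exceptional graph as a thin ring whose cross-section has $a$ vertices. A giant cluster must travel a long way round the ring, so it is prevented by closed cuts across the ring. If a cut occurs at a given place with probability about $e^{-\tau(p)a}$, then the last cuts disappear when $\tau(p)a\approx\log|V|$. For planar tori this can be seen by duality. The same mechanism governs percolation in logarithmic wedges, studied by Grimmett \cite{Gwedge} and by Chayes and Chayes \cite{CC}. In general, however, the cross-section may be an expander and the local limit may be nonamenable. Then $\tau$ cannot be constructed by subadditivity over boxes, and it is not clear that the cost of a cut is a local quantity at all.

We record the direction of the ring as follows.

\begin{defn}
A \emph{slope} on a finite transitive graph $G$ is an antisymmetric real function $\sigma$ on its oriented edges such that:
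\begin{enumerate}
\item $\max|\sigma|=1$, and $\sum_{v\sim u}\sigma(u,v)=0$ for every vertex $u$;
\item the automorphisms that send $\sigma$ to $\pm\sigma$ act transitively on $V$;
\item the sums of $\sigma$ along closed walks form the group $\Lambda\Z$ for some $\Lambda>0$.
\end{enumerate}
We call $\Lambda$ the \emph{circumference} and $a:=|V|/\Lambda$ the \emph{cross-section}.
\end{defn}

For example, the increment of the second coordinate is a slope on $\Z_m\times\Z_{\Lambda}$ with cross-section $m$.

\subsection{Statement of the main result}

Transitive graphs are connected, simple and locally finite. We write $o$ for a fixed vertex, $B_r(v)$ for the ball of radius $r$ about $v$, and $|K_1|$ for the size of the largest cluster. A sequence $(G_n)$ \emph{converges locally} to $H$ if, for each $r$, the rooted balls $B_r(o)$ in $G_n$ and $H$ are eventually isomorphic. Given slopes $\sigma_n$, we write $(G_n,\sigma_n)\to(H,\sigma)$ if these isomorphisms can be chosen so that $\sigma_n\to\sigma$ on every edge. By compactness, this always holds along a subsequence.

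A sequence $(p_n)$ is a \emph{threshold} for $(G_n)$ if, for each $\eps>0$, we have $|K_1|/|V_n|\to0$ in probability at $(1-\eps)p_n$, while at $\min\{1,(1+\eps)p_n\}$ we have $|K_1|\ge c(\eps)|V_n|$ with high probability, for some $c(\eps)>0$. Every sequence of finite transitive graphs with bounded degrees and $|V_n|\to\infty$ has a threshold \cite{Eexist}. The transition is \emph{sharp} if, for each $\eps>0$, we have $|K_1|\le C(\eps)\log|V_n|$ with high probability at $(1-\eps)p_n$. Finally, set
\[
w(G):=\frac{|V|}{\diam G},\qquad \gamma(G):=\diam G\cdot\dist_{\mathrm{GH}}\Big(\frac{\pi}{\diam G}\,G,\;S^1\Big),
\]
where $S^1$ is the unit circle and $\dist_{\mathrm{GH}}$ is the Gromov--Hausdorff distance. We call $w(G)$ the \emph{width} of $G$.

\begin{thm}\label{thm:main}
Let $(G_n)$ be finite transitive graphs converging locally to an infinite transitive graph $H$.
\begin{enumerate}
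\item If $w(G_n)$ is bounded, or if $w(G_n)/\log|V_n|\to\infty$, then the threshold is $p_c(H)$.
\item If $w(G_n)=O(\log|V_n|)$, then for large $n$ the graph $G_n$ has a slope with cross-section $\Theta(w(G_n))$.
\item Suppose that $(G_n,\sigma_n)\to(H,\sigma)$ for slopes whose cross-sections satisfy
\[
a_n\to\infty\qquad\text{and}\qquad a_n/\log|V_n|\to\kappa\in[0,\infty).
\]
Then $p_c(H)<1$, and there is a continuous function $\tau:(0,1)\to[0,\infty)$, depending only on $(H,\sigma)$, with the following properties. It vanishes on $(0,p_c(H)]$ and increases strictly to infinity on $[p_c(H),1)$. The threshold is the number $p_*>p_c(H)$ given by
\[
\kappa\,\tau(p_*)=1,
\]
with $p_*:=1$ when $\kappa=0$. For every $p\in(0,p_*)$,
\begin{equation}\label{eq:size}
\frac1{a_n}\log\frac{|K_1|}{\log|V_n|}\longrightarrow\tau(p)\qquad\text{in probability under }\PP_p.
\end{equation}
\end{enumerate}
\end{thm}

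By item 2 and compactness, every sequence of distinct bounded-degree finite transitive graphs has a subsequence to which item 1 or item 3 applies. So the theorem identifies every limit point of the threshold. In particular, it gives a necessary and sufficient condition for the conclusions of \cite{Easo}.

\begin{cor}\label{cor:main}
For an infinite set $\mathcal G$ of finite transitive graphs with bounded degrees, the following are equivalent:
\begin{enumerate}
\item Percolation on $\mathcal G$ has a sharp transition.
\item Every infinite subset of $\mathcal G$ with a local limit $H$ has threshold $p_c(H)$.
\item There is no infinite subset of $\mathcal G$ along which $w(G)\to\infty$ and $w(G)=O(\log|V|)$.
\end{enumerate}
If these fail, then $\gamma(G)=O(\log\diam G)$ along an infinite subset, and this order is optimal.
\end{cor}

The last assertion confirms the rate suggested in \cite[Section 1.2]{Easo}.

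\subsection{Previous work and strategy of the proof}

The closest earlier result is \cite[Theorem 1.1]{Easo}, which builds on the locality theorem of Easo and Hutchcroft \cite{EH} for infinite graphs. It states that if $G_n\to H$ and $p_c(H)$ is not the threshold, then along a subsequence
\begin{equation}\label{eq:easo}
\gamma(G_n)\le\exp\big((\log\diam G_n)^{1/9}\big).
\end{equation}
We use this theorem in item 1 and work throughout with the graphs that it leaves untreated. Conditions on the width appear in the work of Hutchcroft and Tointon \cite{HT}, who showed that the threshold stays away from $1$ when $w(G)$ exceeds a suitable power of $\log|V|$. Our proof has five steps.

\subsubsection{Circles $\to$ slopes}
A graph that is close to a circle has a distinguished cohomology class, whose harmonic representative is a slope. Unrolling the graph gives a cylinder with a height function. We also show that a ball of radius $r\le a$ contains order $r$ vertices at almost the same height.

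\subsubsection{Local geometry $\to$ disconnection probabilities}
We prove that $|V|^{-1}\log\PP_p(A^-\nconn A^+)$ is continuous under Benjamini--Schramm convergence of bounded-degree graphs with two marked sets. The corresponding statement for minimum cuts follows from Cs\'oka's local algorithm for maximum flow \cite{Csoka}. We express the logarithm as the optimal cost of buying a cut when edges are offered one at a time at random prices. This is a form of the sequential random-perturbation formula for partition functions; see Hazan and Jaakkola \cite{HJ}. Averaging an optimal buyer gives a local but fractional buyer. The key point is that the edges can be offered in an order that allows this buyer to be rounded with almost no loss.

\subsubsection{Short slabs $\to$ long slabs}
The previous step handles slabs of the cylinder with bounded length. We show that much longer slabs are hardly cheaper to cut. The tools are the conditional correlation inequalities of van den Berg, H\"aggstr\"om and Kahn \cite{BHK} and the two-arm method of Aizenman, Kesten and Newman \cite{AKN}; see also \cite{Cerf,Hutch}.

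\subsubsection{Slabs $\to$ surface tension}
Together these steps produce a continuous function $\tau$. Its positivity above $p_c(H)$ comes from the exploration argument of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}, which we adapt to finite graphs in the appendix. The identity $\tau(p_c(H))=0$ would also follow from the recently announced absence of infinite clusters at criticality \cite{OAI}, but we do not use that result.

\subsubsection{Surface tension $\to$ largest cluster}
Finally, we glue crossings of long slabs to build large clusters, and we use cuts in short slabs to confine them.

\subsection{Further discussion}

The theorem says nothing about the parameter $p_*$ itself, where the behaviour should depend on corrections to $\tau(p)a_n$ of lower order. We have no closed formula for $\tau$, and we do not know how regular it is beyond continuity. Like \cite{Easo}, we treat only bounded degrees.

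\section{Circles $\to$ slopes}\label{sec:geometry}

In this section $G$ is a finite transitive graph with degree $d\ge2$ and diameter $D$. Constants depend only on $d$.

Given a slope $\sigma$, define the \emph{cylinder} $X$ as follows. Its vertices are the pairs $(v,t)$ such that $t$ is the sum of $\sigma$ along some walk from $o$ to $v$. We join $(u,t)$ to $(v,t+\sigma(u,v))$ whenever $u\sim v$. Write $h(v,t):=t$ for the \emph{height}, and write $o$ for $(o,0)$. Then $X$ is a connected cover of $G$, and the part of $X$ with heights in an interval of length less than $\Lambda-1$ projects isomorphically onto an induced subgraph of $G$. Put
\[
\rho:=\max\{\dist_X(u,v):|h(u)-h(v)|\le1\}.
\]

Automorphisms that send $\sigma$ to $\pm\sigma$ lift to automorphisms $g$ of $X$ with $h\circ g=\pm h+s$ for a constant $s$. These lifts act transitively. We call those with the plus sign \emph{translations}, and we call $s$ the \emph{shift}. We will use the following facts repeatedly.

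\begin{itemize}
\item[(F1)] The height changes by at most $1$ along each edge. Every vertex has a neighbour at least $1/d$ higher and a neighbour at least $1/d$ lower.
\item[(F2)] Translations have at most two orbits, and every vertex is within distance $1$ of each orbit. The shifts form a group $s_0\Z$ with $0<s_0\le2$, and each shift belongs to finitely many translations.
\item[(F3)] An interval of length $L$ contains the heights of at most $a(L+2)$ vertices, and of at least $a(L-2)/2$ vertices from each orbit. Moreover $|\{|h|\le1\}|\ge a\ge1/2$.
\item[(F4)] Every set of edges separating $\{h\le s\}$ from $\{h\ge t\}$, where $s<t$, has at least $a/2$ elements.
\end{itemize}

Indeed, each vertex has an edge with $|\sigma|=1$, which gives (F1). The translations have index at most two in a transitive group. Two of any three successive vertices on a rising path therefore lie in the same orbit, which gives $s_0\le 2$. A half-open interval of length $s_0$ contains the heights of exactly $as_0$ vertices. If there are two orbits then a reflection exchanges them, so they share these vertices equally. This gives (F3). For (F4), the gradient of $h$ is a divergence-free flow bounded by $1$. Integrating its flux through a level over all levels in $[0,\Lambda)$ shows that the flux is $\Lambda^{-1}\sum_{e\in E}\sigma(e)^2\ge a/2$.

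Note also that if $g$ is a uniformly random translation with shift in an interval $I$, then $gu$ is uniform among the vertices in the orbit of $u$ with height in $h(u)+I$.

\begin{prop}\label{prop:slope}
There exist $c>0$ and $C<\infty$ such that if $\max\{1,\gamma(G)\}\le\gamma\le cD$, then $G$ has a slope with $D/C\le\Lambda\le3D$ and $\rho\le C\gamma$.
\end{prop}

\begin{proof}
There is a map $f:V\to\mathbb R/2D\Z$ with $\gamma$-dense image that changes distances by at most $\gamma$. For each oriented edge, let $\alpha(u,v)$ be the representative of $f(v)-f(u)$ in $[-2\gamma,2\gamma]$. Sums of $\alpha$ along closed walks lie in $2D\Z$. Along a path of length at most $D/2$, the values of $f$ stay within $D/2+\gamma$ of their starting point. So if we join by geodesics eight vertices whose images are almost equally spaced, we obtain a closed walk with sum $2D$.

A point of the circle is determined up to $O(\gamma)$ by its distances, known up to $O(\gamma)$, to two points about a quarter-turn apart. Hence every automorphism $g$ of $G$ satisfies
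\[
f\circ g=\eps_g f+\text{constant}+\varphi_g,\qquad \eps_g\in\{\pm1\},\quad|\varphi_g|\le C\gamma.
\]
For small $c$, it follows that $\alpha\circ g=\eps_g\alpha+\nabla\varphi_g$. Take the orthogonal decomposition $\alpha=\beta+\nabla\varphi$ with $\beta$ divergence-free. Then $\beta\circ g=\eps_g\beta$, and $\beta$ has the same sums along closed walks as $\alpha$. Thus $\sigma:=\beta/m$, with $m:=\max|\beta|>0$, is a slope with $\Lambda=2D/m$. Closed walks are generated by those of length at most $2D+1$, so $\Lambda\le3D$.

If $\eps_g=1$, then $\varphi\circ g-\varphi$ has mean zero and the same gradient as $\varphi_g$. So $\varphi$ varies by $O(\gamma)$ on each orbit of $\{g:\eps_g=1\}$. Let $k:=\lceil\gamma\rceil$, and use (F1) to take a walk of length $2k$ with $\beta\ge m/d$ at each step. Two of its positions at times $0,k,2k$ lie in the same orbit. Summing $\beta=\alpha-\nabla\varphi$ between them gives $km/d\le2k+O(\gamma)$. Therefore $m\le C$ and $\Lambda\ge D/C$.

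Finally, let $u,v\in X$ have $|h(u)-h(v)|\le1$. After moving $v$ by at most one step, they lie in the same translation orbit. The sum of $\alpha$ along the projection of a walk from $u$ to $v$ is then $O(\gamma)$, so their projections are at distance $O(\gamma)$ in $G$. Lift a geodesic between the projections, starting from $u$. Its endpoint differs in height from $v$ by $O(\gamma)<\Lambda$, and so equals $v$.
\end{proof}

For the rest of the section, fix any slope. The next proof is a discrete version of Hopf's argument about horizontal chords \cite{Hopf}.

\begin{lem}\label{lem:chord}
We have $\rho\le8a$, and $|B_r(o)\cap\{|h|\le1\}|\ge\min\{r/4,a\}$ in $X$ for every integer $r\ge1$.
\end{lem}

\begin{proof}
Call $m$ a \emph{chord} if there are two vertices at distance $m$ whose heights differ by at most $1$. By transitivity, one of them can be taken to be $o$. We claim that if $m$ is a chord and $0<j<m$, then $j$ or $m-j$ is a chord. Suppose not, and let $h_0,\dots,h_m$ be the heights along a geodesic that witnesses $m$. Put
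\[
x_i:=h_{i+j}-h_i\quad(0\le i\le m-j),\qquad y_i:=h_{i+m-j}-h_i\quad(0\le i\le j).
\]
Both sequences avoid $[-1,1]$ and move in steps of size at most $2$, so each has constant sign. The signs are opposite because $x_0+y_j=h_m-h_0\in[-1,1]$. This contradicts the identity $\sum_{i<m-j}x_i=\sum_{i<j}y_i$.

It follows that $|B_m(o)\cap\{|h|\le1\}|\ge m/2$ for each chord $m$. Taking $m=\rho$ and using (F3) gives $\rho\le8a$. If $r\ge\rho$, the second assertion follows from (F3). Otherwise, apply the claim to the smallest chord $m>r$, with $j=\lfloor m/2\rfloor$, to find a chord in $[r/2,r]$.
\end{proof}

\begin{lem}\label{lem:cover}
For every integer $2\le q\le a$ there is a set $Q\subseteq B_{4q+1}(o)\cap\{|h|\le2\}$ with $|Q|\le(d+1)q$ and the following property. For each $s$, the layer $\{s\le h\le s+1\}$ is covered by at most $Ca(\log q)/q$ translates of $Q$ with shifts in $[s-2,s+3]$.
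\end{lem}

\begin{proof}
Let $Q$ consist of $q$ vertices of $B_{4q}(o)\cap\{|h|\le1\}$ and their neighbours. By (F2), it contains at least $q/(d+1)$ vertices of each orbit. By (F3), a random translate with shift in $[s-2,s+3]$ covers a given vertex of the layer with probability at least $q/(7(d+1)a)$. So $\lceil7(d+1)a(\log q)/q\rceil$ independent translates leave at most $3a/q$ vertices uncovered on average. Cover each of these by one more translate.
\end{proof}

\section{Local geometry $\to$ disconnection probabilities}\label{sec:local}

This section does not use transitivity. A \emph{network} $\mathcal N$ is a finite graph, possibly disconnected, with two disjoint sets of vertices $A^-$ and $A^+$ called \emph{terminals}. A \emph{cut} is a set of edges that meets every path from $A^-$ to $A^+$. Put
\[
F_p(\mathcal N):=-\log\PP_p(A^-\nconn A^+).
\]
A sequence of networks is \emph{Benjamini--Schramm convergent} if, for each $r$, the ball of radius $r$ about a uniform vertex, with its terminals marked, converges in distribution.

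\begin{prop}\label{prop:local}
Let $(\mathcal N_n)$ be a Benjamini--Schramm convergent sequence of networks with bounded degrees. Then $F_p(\mathcal N_n)/|V(\mathcal N_n)|$ converges for every $p\in(0,1)$.
\end{prop}

By interleaving two sequences, we see that the limit depends only on $p$ and the limiting laws of the balls.

\subsection{Buying a cut}

Fix $p\in(0,1)$ and an integer $k\ge1$. Let $\psi\ge0$ be a random variable with $\PP(\psi>u)=pe^{-u}/(1-p+pe^{-u})$ for $u\ge0$. Integrating gives
\begin{equation}\label{eq:price}
\EE\min\{\psi,u\}=-\log(1-p+pe^{-u})\qquad\text{for }u\in[0,\infty].
\end{equation}
Independently, give each edge $e$ a uniform \emph{label} in $[0,1]$ and \emph{prices} $\psi_0(e),\dots,\psi_k(e)$ distributed as $\psi$. Order the pairs $(t,e)$ first by $t$ and then by the label of $e$.

A \emph{schedule} is a random partition $E_0\sqcup\dots\sqcup E_k$ of the edges in which $E_t$ is a function of the labels and of $\psi_0,\dots,\psi_{t-1}$. The edges of $E_t$ are offered for sale in round $t$, in the order of their labels. A \emph{strategy} decides whether to buy $e\in E_t$, at price $\psi_t(e)$, as a function of the labels and of the prices up to and including $(t,e)$. It is \emph{successful} if the edges bought almost surely form a cut.

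\begin{lem}\label{lem:buy}
For every schedule, the least expected cost of a successful strategy is $F_p(\mathcal N)$. It is attained by a strategy, called greedy, whose purchases in a round do not depend on how later rounds are scheduled.
\end{lem}

\begin{proof}
At any stage, let $\Phi$ be minus the logarithm of the probability of $\{A^-\nconn A^+\}$ when bought edges are closed, declined edges are open, and the other edges have law $\PP_p$. Initially $\Phi=F_p(\mathcal N)$. At the end, $\Phi$ is $0$ if we have bought a cut and $\infty$ otherwise. Suppose that $\Phi<\infty$, and let $\Phi_0\le\Phi_1$ be its next values if the next edge is bought or declined. By \eqref{eq:price},
\[
\Phi=-\log\big((1-p)e^{-\Phi_0}+pe^{-\Phi_1}\big)=\EE\min\{\psi+\Phi_0,\Phi_1\}.
\]
The next price is independent of the past. So the sum of $\Phi$ and the amount paid is a submartingale for every successful strategy. It is a martingale for the strategy that buys exactly when the price is less than $\Phi_1-\Phi_0$, and this strategy is successful.
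\end{proof}

\subsection{Passing to the limit}

We may assume that the average degree of $\mathcal N_n$ has a positive limit, since $F_p(\mathcal N)\le|E(\mathcal N)|\log\frac1{1-p}$. Let $\mathbf P_n$ be the law of $\mathcal N_n$, with labels and prices, rooted at a uniform edge. Let $\mathbf P$ be the law of the local limit, with the same decorations. A function is \emph{local} if it is a measurable function of the isomorphism class of a decorated ball of fixed radius about the root. The law of each such ball converges in total variation.

We evaluate functions at other edges by moving the root. Since labels are distinct, every edge in the component of the root has an \emph{address} $\iota$: a finite list of instructions of the form ``move to the adjacent edge with the $i$th smallest label''. If $g$ is bounded and local and vanishes where $\iota$ is undefined, then
\begin{equation}\label{eq:transport}
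\mathbf E[g\cdot(f\circ\iota)]=\mathbf E[g^\iota f],\qquad\text{where }g^\iota(e):=\sum_{e':\,\iota(e')=e}g(e'),
\end{equation}
and $g^\iota$ is again bounded and local. For $\mathbf E_n$ this is an interchange of sums. It passes to $\mathbf E$ for local $f$, and then for all bounded measurable $f$.

We need two notions of convergence for functions $f^n$ of the edges and decorations of $\mathcal N_n$.

For $[0,1]$-valued functions, say that $f^n\to f$ \emph{weakly} if $\mathbf E_n[f^ng]\to\mathbf E[fg]$ for every bounded local $g$. A weak limit always exists along a subsequence. Indeed, the conditional expectations of $f^n$ given the ball of radius $r$ have subsequential weak limits in $L^2(\mathbf P)$. After diagonalising, these limits form a bounded martingale in $r$, and we take $f$ to be its limit.

For functions with values in a fixed finite set, say that $f^n\to f$ \emph{strongly} if for each $\eps>0$ some local $g$ satisfies $\mathbf P(f\ne g)<\eps$ and $\limsup_n\mathbf P_n(f^n\ne g)<\eps$. By \eqref{eq:transport} and a union bound, strong convergence is preserved when we apply a rule of bounded radius.

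Let $\mathcal F_t$ be generated by the local functions that ignore all prices later than $(t,\text{root})$. Every finite-valued $\mathcal F_t$-measurable $f$ is a strong limit, \emph{along the whole sequence}, of local functions $f^n$ of this kind. To see this, choose such local functions $g_i$ with $\mathbf P(f\ne g_i)\to0$, and take $f^n=g_{i(n)}$ with $i(n)\to\infty$ slowly enough.

\begin{proof}[Proof of Proposition \ref{prop:local}]
Write $z_n:=F_p(\mathcal N_n)/|E(\mathcal N_n)|$ and $z:=\liminf z_n$, and fix a subsequence along which $z_n\to z$. We will construct strategies for every $n$ showing that $\limsup z_n\le z+\EE\psi/k$. Since $k$ is arbitrary, this suffices.

\emph{The schedule.} Given \emph{delays} $\Delta_t(e)\in\{1,\dots,k+1\}$, define sets of vertices $U_t$ and sets of edges $E_t$ as follows. Start from $U_0:=A^-$. For $t<k$, let $E_t$ consist of the edges that touch $U_t$ and belong to no earlier $E_s$, and put
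\[
U_{t+1}:=U_t\cup\{\text{endpoints of edges }e\in E_s\text{ with }s\le t\text{ and }s+\Delta_s(e)\le t+1\}.
\]
Let $E_k$ consist of the remaining edges. Both $U_t$ and $E_t$ are obtained from $\Delta_0,\dots,\Delta_{t-1}$ by a rule of bounded radius. If we give $e\in E_s$ the length $\Delta_s(e)$, then every vertex of $U_t$ is joined to $A^-$ by a path of length at most $t$.

We choose delays $\Delta^n_t$ on $\mathcal N_n$ and $\Delta_t$ on the limit by induction on $t$. Suppose that this has been done for $s<t$, with $\Delta^n_s\to\Delta_s$ strongly. Then $E^n_t$ and $E_t$ are defined, and $\mathbf 1_{E^n_t}\to\mathbf 1_{E_t}$ strongly. Let $x^n_t(e)$ indicate that the greedy strategy on $\mathcal N_n$ buys $e$ in round $t$. Refine our subsequence so that $x^n_t\to x_t$ weakly. The limit vanishes outside $E_t$. It is $\mathcal F_t$-measurable, because $\mathbf E_n[x^n_tg]$ does not change when we integrate the later prices out of $g$. Set
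\[
\Delta_t:=\lfloor kx_t\rfloor+1.
\]
Choose local functions $\Delta^n_t$ that ignore later prices and converge strongly to $\Delta_t$ along the whole sequence. This completes the induction, and $(E^n_t)_{t}$ is a schedule for every $n$.

\emph{The averaged buyer.} Lemma \ref{lem:buy} gives $\sum_t\mathbf E_n[\psi_tx^n_t]=z_n$. Truncating the prices and taking limits, we obtain $\sum_t\mathbf E[\psi_tx_t]\le z$. Since $E_t$ is independent of $\psi_t$, it follows that
\begin{equation}\label{eq:budget}
\sum_t\mathbf E[\psi_t\Delta_t\mathbf 1_{E_t}]\le kz+\EE\psi.
\end{equation}
Next, fix a finite list of addresses. On the local event that they describe a path from $A^-$ to $A^+$, the sum of $\sum_tx^n_t$ over this path is at least $1$. By \eqref{eq:transport}, this inequality passes to the weak limit. Thus, $\mathbf P$-almost surely, $\sum_tx_t$ has total at least $1$ on every path from $A^-$ to $A^+$. Every such path has length greater than $k$, so
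\begin{equation}\label{eq:miss}
U_k\cap A^+=\emptyset\qquad\mathbf P\text{-almost surely.}
\end{equation}

\emph{Rounding.} For $j\in\{0,\dots,k-1\}$, consider the strategy on $\mathcal N_n$ that buys $e\in E^n_t$ exactly when $t\le j$ and either $t+\Delta^n_t(e)>j$ or $e$ touches $A^+$. This decision uses no later price. Every edge touching $U^n_j$ is offered by round $j$, and if it is declined then both its endpoints lie in $U^n_j\setminus A^+$. So the strategy buys every edge leaving $U^n_j\setminus A^+$, and it is successful.

An edge $e\in E^n_t$ satisfies $t\le j<t+\Delta^n_t(e)$ for at most $\Delta^n_t(e)$ values of $j$. Any other purchase is of an edge touching $U^n_k\cap A^+$. By \eqref{eq:miss} and strong convergence, the root is such an edge with probability $o(1)$. The prices are square-integrable, so summing the bound of Lemma \ref{lem:buy} over $j$ gives
\[
kz_n\le\sum_t\mathbf E_n[\psi_t\Delta^n_t\mathbf 1_{E^n_t}]+o(1)\le kz+\EE\psi+o(1),
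\]
where the last step uses strong convergence and \eqref{eq:budget}.
\end{proof}

\section{Short slabs $\to$ long slabs}\label{sec:long}

We return to the cylinder $X$ of a slope. The \emph{slab} $W(s,t)$, of \emph{length} $t-s$, is the network induced by $\{s-1\le h\le t+1\}$ with terminals $A^-=\{h\le s\}$ and $A^+=\{h\ge t\}$. A \emph{crossing} is an open path in the slab between its terminals. Write $F_p(s,t):=F_p(W(s,t))$ and $F_p(L):=F_p(0,L)$. This quantity decreases when the interval grows, so (F2) gives
\begin{equation}\label{eq:shift}
F_p(L+2)\le F_p(s,s+L)\le F_p(L-2)\qquad\text{for }L>2.
\end{equation}
In this section $p\in[\eta,1-\eta]$ and constants depend only on $d$ and $\eta>0$. Closing all edges across one level shows that $F_p(s,t)\le Ca$.

\begin{prop}\label{prop:long}
There exists $L_0(d,\eta)$ such that if $L_0\le\ell\le L$ and $(\log2L)^3\le a$, then
\[
F_p(\ell)\le F_p(L)+2a(\log\ell)^{-1/4}.
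\]
\end{prop}

We will shorten the slab by a constant factor at a time. Each step takes place at a scale $L$ satisfying
\begin{equation}\label{eq:scale}
L\ge L_0,\qquad(\log L)^3\le a,\qquad F_p(L/2)\ge a(\log L)^{-1/4}.
\end{equation}
The first lemma says that at such a scale a small set rarely meets two large clusters, even if we force a cut.

\begin{lem}\label{lem:unique}
Assume \eqref{eq:scale}. Let $\nu$ be percolation on $W=W(s,s+L)$, either unconditioned or conditioned to have no crossing. Call a cluster of $W$ large if it has at least $L^{1/4}$ vertices. Let $T$ be a connected set that meets $\{|h|\le1\}$ and has $|T|\le e^{\sqrt{\log L}}$. If $g$ is an independent uniform translation with shift in $[s+0.4L,s+0.6L]$, then $gT$ meets two large clusters with probability at most $1/\log L$.
\end{lem}

\begin{proof}
The slab has at most $2aL$ vertices and $daL$ edges, and $\nu\le e^{Ca}\PP_p$. In particular, an event of $\PP_p$-probability at most $\exp(-aL^{0.1})$ has $\nu$-probability at most $1/L$. Put $q:=\lfloor c_0\log L\rfloor$ and $r:=4q+1$, with $c_0$ a small constant. Call $v$ \emph{central} if $h(v)\in[s+L/3,s+2L/3]$.

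\emph{Balls that meet no large cluster.} Take $Q$ from Lemma \ref{lem:cover} and put $\delta:=\PP_p(Q\nconn\{h\ge L/4\})$ in $X$. Cover the layer $\{0\le h\le1\}$ by translates of $Q$. Harris' inequality gives $e^{-F_p(L/2)}\ge\delta^{Ca(\log q)/q}$, so
\[
\delta\le\exp\big(-c(\log L)^{3/4}/\log\log L\big).
\]
Let $Y_1$ count the central $v$ such that $B_r(v)$ meets no large cluster. By transitivity, any ball of radius $r$ is the start of an open path with $\lceil L^{1/4}\rceil$ vertices with probability at least $1-\delta$. Hence $\EE_pY_1\le2aL\delta$. Changing one edge changes $Y_1$ by at most $2L^{1/4}|B_r(o)|\le L^{1/3}$. By McDiarmid's inequality, $Y_1$ exceeds its mean by $aL^{0.9}$ with $\PP_p$-probability at most $\exp(-aL^{0.1})$. Therefore
\begin{equation}\label{eq:Y1}
\EE_\nu Y_1\le CaL(\delta+L^{-0.1}).
\end{equation}

\emph{Edges between large clusters.} Let $Y_2$ count the edges that join distinct large clusters. For a set of vertices $S$, let $\xi(S)$ be the sum of $p-\mathbf 1(e\text{ is open})$ over all edges $e$ touching a cluster that meets $S$. Exploring these clusters and applying Azuma's inequality gives
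\[
\PP_p\big(|\xi(S)|>aL^{0.9}\big)\le2\exp\big(-aL^{0.8}/(2d)\big).
\]
There are at most $\exp(CaL^{3/4}\log L)$ sets $S$ with $|S|\le|V(W)|L^{-1/4}$. So with $\nu$-probability at least $1-1/L$, all of them satisfy $|\xi(S)|\le aL^{0.9}$. Split the large clusters into two classes so that at least $Y_2/2$ edges run between the classes. Let $S_1$ and $S_2$ contain one vertex from each cluster of the respective class. Then $\xi(S_1)+\xi(S_2)-\xi(S_1\cup S_2)\ge pY_2/2$. It follows that $\EE_\nu Y_2\le CaL^{0.9}$.

\emph{Balls that meet two large clusters.} Let $Y_3$ count the central $v$ such that $B_{r+1}(v)$ meets two large clusters. Such a ball contains a path of length at most $2r+2$ whose ends lie in distinct large clusters and whose interior vertices lie in small clusters. Open all edges of this path except the last. The last edge then joins distinct large clusters. No crossing is created, since a small cluster meeting the ball cannot reach a terminal. For a fixed path, this operation loses a factor of at most $p^{-(2r+2)}$ in probability. Given the last edge, there are at most $C^r$ choices of $v$ and the path. So for small $c_0$,
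\begin{equation}\label{eq:Y3}
\EE_\nu Y_3\le C^r\,\EE_\nu Y_2\le aL^{0.95}.
\end{equation}

Suppose that no vertex of $gT$ is counted by $Y_1$ or $Y_3$. Then for each $v\in gT$ exactly one large cluster meets $B_{r+1}(v)$, and it also meets $B_r(v)$. Adjacent vertices see the same cluster, so at most one large cluster meets $gT$. For each $u\in T$, the vertex $gu$ is uniform on at least $aL/20$ central vertices. By \eqref{eq:Y1} and \eqref{eq:Y3}, the required probability is at most $C|T|(\delta+L^{-0.05})\le1/\log L$.
\end{proof}

We combine this with the following case of \cite[Theorems 1.3 and 1.4]{BHK}, obtained by contracting each terminal set to a vertex.

\begin{thm}[van den Berg--H\"aggstr\"om--Kahn]\label{thm:bhk}
Let $S$ and $S'$ be sets of vertices in a network, and condition on $A^-\nconn A^+$. Then $\{S\nconn A^-\}$ is positively correlated with $\{S'\nconn A^-\}$ and negatively correlated with $\{S'\nconn A^+\}$.
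\end{thm}

Taking $S'$ to be a set of extra terminals, we deduce that
\begin{equation}\label{eq:monotone}
\PP_p(S\nconn A^-\mid A^-\nconn A^+)\text{ is nondecreasing in }A^+\text{ and nonincreasing in }A^-.
\end{equation}

\begin{lem}\label{lem:step}
If \eqref{eq:scale} holds, then $F_p(3L/4)\le F_p(L)+a(\log L)^{-2}$.
\end{lem}

\begin{proof}
Let $\nu$ be percolation on $W(0,L)$ conditioned to have no crossing. Take $Q$ from Lemma \ref{lem:cover} with $q:=\lfloor(\log L)^3\rfloor$, and apply Lemma \ref{lem:unique} to a union of geodesics from $o$ to the vertices of $Q$. We obtain a translation $g$, with shift $t\in[0.4L,0.6L]$, such that $gQ$ is connected to both terminals with $\nu$-probability at most $1/2$. So one of the events $\{gQ\nconn A^-\}$ and $\{gQ\nconn A^+\}$ has probability at least $1/4$. We treat the first case; the second follows by reversing the direction of the heights.

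Translating $gQ$ upwards is equivalent to translating the two terminal half-cylinders downwards, which shrinks $A^-$ and enlarges $A^+$. By \eqref{eq:monotone}, applied in a large finite part of $X$, we have $\nu(g'Q\nconn A^-)\ge1/4$ for every translation $g'$ with shift in $[t,t+5]$. The layer $P:=\{t+2\le h\le t+3\}$ is covered by $Ca(\log q)/q$ such translates. By positive correlation,
\[
\nu(P\nconn A^-)\ge4^{-Ca(\log q)/q}\ge\exp\big(-a(\log L)^{-2}\big).
\]
On this event $W(0,t+3)$ has no crossing. That slab has length at most $0.6L+3$, so the lemma follows from \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Put $\ell_i:=(4/3)^i\ell$. Let $j$ be the first index such that $\ell_j\ge L$ or $F_p(\ell_j)<a(\log\ell)^{-1/4}$. In either case $F_p(\ell_j)\le F_p(L)+a(\log\ell)^{-1/4}$. The scales $\ell_1,\dots,\ell_j$ satisfy \eqref{eq:scale}, so Lemma \ref{lem:step} gives
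\[
F_p(\ell)-F_p(\ell_j)\le a\sum_{i\ge1}(\log\ell_i)^{-2}\le\frac{Ca}{\log\ell}\le a(\log\ell)^{-1/4}.\qedhere
\]
\end{proof}

\section{Slabs $\to$ surface tension}\label{sec:tension}

We now consider sequences such that
\begin{equation}\label{eq:setting}
(G_n,\sigma_n)\to(H,\sigma),\qquad a_n\to\infty,\qquad\Lambda_n\to\infty.
\end{equation}
The cylinders then converge locally to $H$ as well. We often omit the index $n$.

\begin{prop}\label{prop:tension}
Assume \eqref{eq:setting}. There is a continuous function $\tau:(0,1)\to[0,\infty)$, depending only on $(H,\sigma)$, such that
\[
F_p(s,s+L_n)/a_n\to\tau(p)\quad\text{uniformly in }s,
\]
whenever $L_n\to\infty$ and $\log L_n=o(a_n^{1/3})$. Moreover $p_c(H)<1$, and $\tau$ vanishes on $(0,p_c(H)]$ and increases strictly to infinity on $[p_c(H),1)$.
\end{prop}

For positivity we need the following finite version of the supercritical sharpness theorem of \cite{DERST}. Its proof is in the appendix.

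\begin{lem}\label{lem:separation}
For all $0<p'<p<1$ there exists $\delta>0$ such that for all $d\ge2$ and $r\ge1$ there exists $c>0$ with the following property. Suppose that a network has degrees at most $d$, that every cut has at least $m$ edges, and that $\PP_{p'}(B_r(v)\conn A^-\cup A^+)\ge1-\delta$ for every vertex $v$. Then $\PP_p(A^-\nconn A^+)\le2e^{-cm}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:tension}]
\emph{Existence and continuity.} Fix $\ell$, and let $\overline F_p(\ell)$ be the average of $F_p(s,s+\ell)$ over $s\in[0,\Lambda)$. Let $\mathcal N_n$ be the disjoint union of the slabs $W(s,s+\ell)$ over equally spaced values $s\in[0,\Lambda)$, each taken with its terminals in both orders. If the spacing tends to zero fast enough, then
\[
\frac{F_p(\mathcal N_n)}{|V(\mathcal N_n)|}=\frac{\overline F_p(\ell)}{(\ell+2)a}+o(1).
\]
By transitivity, the view from a uniform vertex of $\mathcal N_n$ agrees, with probability $1-o(1)$, with the view from $o$ in $W(u,u+\ell)$, where $u$ is uniform in $[-\ell-1,1]$ and the terminals are in random order. Heights near $o$ converge because $\sigma_n\to\sigma$. So for almost every $u$, each ball in this rooted network is eventually constant and determined by $(H,\sigma)$ and $u$. Proposition \ref{prop:local} now shows that $\tau_\ell(p):=\lim_n\overline F_p(\ell)/a$ exists and depends only on $(H,\sigma)$.

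Let $\tau$ be the decreasing limit of $\tau_\ell$. By \eqref{eq:shift} and Proposition \ref{prop:long}, for large $\ell$ and then large $n$,
\[
0\le\overline F_p(\ell)-F_p(s,s+L_n)\le2a(\log(\ell-2))^{-1/4}.
\]
This proves the stated convergence. It also shows that $\tau_\ell\to\tau$ uniformly on compact subsets of $(0,1)$. Each $\tau_\ell$ is continuous, because $|\partial_pF_p(\mathcal N)|\le|E(\mathcal N)|/\min\{p,1-p\}$. Hence $\tau$ is continuous.

\emph{Vanishing.} Apply Harris' inequality to the at most $3a$ vertices of a layer. For each fixed $m$, this gives $\tau(p)\le-3\log\PP^H_p(\text{the cluster of }o\text{ has fewer than }m\text{ vertices})$. So $\tau(p)=0$ for $p<p_c(H)$.

Along a rising path of length $r$ from $o$ there are order $r$ vertices whose heights differ pairwise by at least $3$. Applying Lemma \ref{lem:chord} at each of them and letting $n\to\infty$ gives $|B_{2r}(o)|\ge cr^2$ in $H$. Transitive graphs of superlinear growth have $p_c<1$ \cite{DGRSY}. By continuity, $\tau(p_c(H))=0$.

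\emph{Positivity.} Let $p_c(H)<p''<p'<p$, and take $\delta$ from Lemma \ref{lem:separation}. Choose $r$ with $\PP^H_{p''}(B_r(o)\conn\infty)\ge1-\delta/2$. Fix $\ell$ and $M$. For large $n$, each ball $B_r(v)$ in $X$ meets a $p''$-cluster with at least $M$ vertices with probability at least $1-\delta/2$. Suppose that this cluster is contained in $\{s<h<s+\ell\}$. By (F1), each of its vertices starts a path of length at most $d\ell+1$ to $\{h\ge s+\ell\}$. If $M$ is large, many of these paths are disjoint, so raising the parameter to $p'$ opens one of them with probability at least $1-\delta/2$. A ball in $W(s,s+\ell)$ either meets a terminal or agrees with the ball in $X$. Thus Lemma \ref{lem:separation} applies to this slab, with $m=a/2$ by (F4). Its constant $c$ does not depend on $\ell$, so $\tau(p)\ge c/2$.

Finally, for an increasing event $\mathcal A$ depending on finitely many edges, $\log\PP_p(\mathcal A)/\log p$ is nonincreasing in $p$ \cite[Theorem 2.38]{Grimmett}. Applying this to the closed edges shows that $\tau(p)/\log\frac1{1-p}$ is nondecreasing. So $\tau$ increases strictly to infinity on $[p_c(H),1)$.
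\end{proof}

\section{Surface tension $\to$ largest cluster}\label{sec:cluster}

Write $N:=|V|=a\Lambda$.

\begin{prop}\label{prop:cluster}
Assume \eqref{eq:setting}, and fix $p\in(0,1)$.
\begin{enumerate}
\item If $\liminf\tau(p)a/\log N>1$ and $\log\rho=O((\log\Lambda)^{1/3})$, then $\PP_p(|K_1|\ge cN)\to1$ for some $c>0$.
\item If $a/\log N\to\kappa<\infty$ and $\kappa\tau(p)<1$, then \eqref{eq:size} holds.
\end{enumerate}
\end{prop}

We begin with an upper bound that holds for every slope.

\begin{lem}\label{lem:upper}
There is a universal constant $C$ such that for every $\ell\ge3$,
\[
\PP_p\big(|K_1|\le C\ell a\,e^{F_p(\ell-2)}\log N\big)\ge1-1/N.
\]
\end{lem}

\begin{proof}
Put $k:=\lfloor\Lambda/(\ell+3)\rfloor\le N$ and $j:=\lceil2e^{F_p(\ell-2)}\log N\rceil$. If $k\le j$, the bound is trivial. Otherwise, place $k$ disjoint equally spaced slabs of length $\ell$ around $G$. By \eqref{eq:shift}, each is uncrossed with probability at least $e^{-F_p(\ell-2)}$, independently of the others. So with probability at least $1-kN^{-2}$, no $j$ consecutive slabs are all crossed. On this event, the lift of any cluster has heights in an interval of length $O(j\ell)$. Now apply (F3).
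\end{proof}

For the lower bounds, call a cluster of a slab a \emph{crossing cluster} if it meets both terminals.

\begin{lem}\label{lem:dense}
Assume \eqref{eq:setting} and $\tau(p)>0$. There exists $c>0$ such that the following holds whenever $L\to\infty$, $\log L=o(a^{1/3})$ and $\log\rho=o(\sqrt{\log L})$. With high probability, uniformly in $s$, the slab $W(s,s+L)$ has a crossing cluster with at least $caL$ vertices.
\end{lem}

\begin{proof}
Choose $p'<p$ with $\tau(p')>0$. If there are at most $j$ edge-disjoint crossings at $p$, then by Menger's theorem closing at most $j$ edges destroys every crossing. Thinning from $p$ to $p'$ shows that this has probability at most $(p/(p-p'))^je^{-F_{p'}(s,s+L)}$. So with high probability there are $J:=\lceil c'a\rceil$ edge-disjoint crossings, for a constant $c'>0$.

By Proposition \ref{prop:tension}, condition \eqref{eq:scale} holds for large $n$. Let $P:=\{0\le h\le1\}$. Apply Lemma \ref{lem:unique} to a geodesic between each pair of vertices of $P$, and average. We find a translate $gP$ inside the slab in which the expected number of pairs of vertices lying in distinct large clusters is at most $9a^2/\log L$. Every crossing visits $gP$, and each vertex lies on at most $d$ of our crossings. So with high probability only $o(J^2)$ pairs of these crossings lie in different clusters. One cluster then contains at least half of them, and so has at least $JL/d$ vertices.
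\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
The upper bound in \eqref{eq:size} follows from Lemma \ref{lem:upper} with $\ell=a$ and Proposition \ref{prop:tension}. In item 2, a longest geodesic contains $N^{1-o(1)}$ disjoint paths of length $\lfloor c\log N\rfloor$. For small $c$, one of them is open with high probability. This proves the lower bound when $\tau(p)=0$, so assume from now on that $\tau(p)>0$.

Along any subsequence with $\Lambda\le\exp(3a^{1/4})$, item 1 follows from Lemma \ref{lem:dense} with $L=\Lambda/2$. There is no such subsequence in item 2. So we may assume that $\Lambda>L^3$, where $L:=\exp(a^{1/4})$.

Put $k:=\lfloor\Lambda/L^2\rfloor$ and $s_i:=i\Lambda/k$, and view the slabs $W(s_i,s_{i+2})$ as subgraphs of $G$. Call $i\in\Z/k\Z$ \emph{good} if $W(s_i,s_{i+2})$ has a crossing and $W(s_i,s_{i+1})$ has at most one crossing cluster. Along a run of consecutive good indices, all crossing clusters of the slabs $W(s_i,s_{i+2})$ belong to the same cluster of $G$.

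Since $\rho\le8a$, the layer $\{0\le h\le1\}$ lies in a connected set with $O(a^2)$ vertices. By Lemma \ref{lem:unique}, a slab of length $L$ therefore has at least two crossing clusters with probability at most $1/2$. The slab $W(s_i,s_{i+1})$ contains at least $L/2$ disjoint slabs of length $L$, and if it has two crossing clusters then so does each of them. Hence
\begin{equation}\label{eq:bad}
\PP_p(i\text{ is not good})\le e^{-F_p(s_i,s_{i+2})}+2^{-L/2}=e^{-(\tau(p)+o(1))a}.
\end{equation}

In item 1, a union bound shows that all indices are good with high probability. By Lemma \ref{lem:dense} and Markov's inequality, with high probability at least half of the slabs $W(s_i,s_{i+2})$ have a crossing cluster with at least $ca\Lambda/k$ vertices. Each vertex lies in at most three of these slabs, so $|K_1|\ge cN/6$.

In item 2, fix $0<x<\tau(p)$, and put $\eps:=e^{-xa}$ and $j:=\lceil c\eps^{-1}\log N\rceil$. By \eqref{eq:bad}, each index fails to be good with probability at most $\eps$. Its status is independent of those of all but four other indices. By the Lov\'asz local lemma, a given run of $j$ indices is good with probability at least $(1-2\eps)^j\ge N^{-3c}$. Since $k=N^{1-o(1)}$, we can find $N^{1-\kappa x-o(1)}$ independent runs. If $3c<1-\kappa x$, one of them is good with high probability, and then $|K_1|\ge j$. Letting $x\uparrow\tau(p)$ completes the proof.
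\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We use one more result from the literature. By a theorem of Benjamini, Finucane and Tessera \cite[Theorem 4]{BFT}, finite transitive graphs with $|V|\to\infty$ and $|V|\le(\diam G)^{1+o(1)}$ satisfy $\gamma(G)=o(\diam G)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Item 2 follows from this result and Proposition \ref{prop:slope}.

In item 3 we have $\Lambda=|V|^{1-o(1)}$ and $\rho\le8a=O(\log|V|)$. So Propositions \ref{prop:tension} and \ref{prop:cluster} apply. For $p\in(p_*,1)$ they give a giant cluster. For $p<p_*$ they give \eqref{eq:size}, and hence $|K_1|\le|V|^{\kappa\tau(p)+o(1)}=o(|V|)$ with high probability.

We turn to item 1. If the width is bounded, then item 2 supplies slopes with bounded cross-section. Since $F_p(1)=O(a)$, Lemma \ref{lem:upper} shows that $|K_1|=O(\log|V|)$ with high probability for every $p<1$. So the threshold is $1$. By (F3), the graph $H$ has linear growth. It therefore has infinitely many disjoint cutsets of bounded size separating $o$ from infinity, and $p_c(H)=1$.

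Now let $w(G_n)/\log|V_n|\to\infty$, and suppose that $p_c(H)$ is not the threshold. Pass to a subsequence along which the threshold converges to some $q\ne p_c(H)$. For $p<p_c(H)$, local convergence shows that the size of the cluster of $o$ is tight, so there is no giant. Thus $q>p_c(H)$. By Easo's theorem, we may assume \eqref{eq:easo}. Proposition \ref{prop:slope} then gives slopes with $\Lambda\to\infty$, $a/\log|V|\to\infty$ and $\log\rho=O((\log\Lambda)^{1/9})$. Along a further subsequence, \eqref{eq:setting} holds. For $p\in(p_c(H),q)$ we have $\tau(p)>0$, so Proposition \ref{prop:cluster} gives a giant cluster at $p$. This contradicts the choice of $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The equivalence of items 1 and 2 is \cite[Proposition 2.9]{Easo}. Suppose that item 3 holds, and take a sequence of distinct graphs in $\mathcal G$ with local limit $H$. Every subsequence has a further subsequence covered by Theorem \ref{thm:main}(1), so the threshold converges to $p_c(H)$. If item 3 fails, then Theorem \ref{thm:main}(2) and (3) give a locally convergent sequence with threshold $p_*>p_c(H)$.

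For the bound on $\gamma$, recall that $\rho\le8a$. It therefore suffices to show that every slope satisfies $\gamma(G)=O(\rho)$. Let $f(s)$ be the least distance in $X$ between two vertices whose heights differ by at least $s$. Translating an optimal pair and using (F1) and (F2), we obtain
\[
\dist_X(u,v)=f(|h(u)-h(v)|)+O(\rho)\qquad\text{for all }u,v.
\]
Splitting a geodesic and applying the triangle inequality give $f(s+t)=f(s)+f(t)+O(\rho)$. So $\lim_j2^{-j}f(2^js)$ exists and is within $O(\rho)$ of $f(s)$. This limit is additive and monotone, and hence equals $\lambda s$ for some $\lambda\in[1,d]$. It follows that $G$ is within Gromov--Hausdorff distance $O(\rho)$ of a circle of circumference $\lambda\Lambda=2\diam G+O(\rho)$, as required.

Finally, the tori $\Z_m\times\Z_{2^m}$ violate item 3. They contain three vertices at mutual distance $2\lfloor m/4\rfloor$, whereas among three nearby points of a long circle, one lies between the other two. So these tori have $\gamma(G)\ge c\log\diam G$.
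\end{proof}

\section*{Appendix: Proof of Lemma \ref{lem:separation}}

This is the argument of \cite{DERST}, which is written there for infinite transitive graphs. We give the details in our setting.

Define $\eta$ by $1-p=(1-p')(1-\eta)^3$. Take independent percolations $\omega_0$, of parameter $p'$, and $\xi,\zeta,\chi$, of parameter $\eta$. Put $\omega':=\omega_0\cup\xi\cup\zeta$ and $\omega:=\omega'\cup\chi$. Choose $\delta\le(\eta/6)^2$ so small that every random variable $J\ge0$ satisfies
\begin{equation}\label{eq:thin}\tag{A.1}
\EE(1-p')^J\le\sqrt\delta\quad\Longrightarrow\quad\EE(1-\eta)^J\le\eta/6.
\end{equation}
This is possible by Jensen's inequality. Put $b:=d^{r+1}$, choose an integer $k$ with $(1-\eta^{db})^k\le\eta/6$, and set $t:=\lfloor m/(4db^2k)\rfloor$.

Let $S$ be the set of vertices connected to $A^-$ in $\omega$, and let $K'$ be the set connected to $A^+$ in $\omega'$. Let $\mathcal E$ be the event that $S\cap A^+=\emptyset$ and at least $t$ edges join $S$ to $K'$. We will show that
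\begin{equation}\label{eq:sandwich}\tag{A.2}
(1-\eta/2)^t\,\PP_p(A^-\nconn A^+)\le\PP(\mathcal E)\le(1-\eta)^t.
\end{equation}
This gives $\PP_p(A^-\nconn A^+)\le e^{-\eta t/2}$, which proves the lemma.

For the upper bound, first reveal $K'$, and then reveal the $\omega$-clusters of $A^-$ in the complement of $K'$. On $\mathcal E$, their union is $S$. We have not examined $\chi$ on the edges between the two sets, and all these edges must be closed in $\chi$.

For the lower bound, condition on a value of $S$ that is disjoint from $A^+$. The percolations on the graph $G'$ induced by $V\setminus S$ keep their product law. Starting from $K=A^+$, we grow a set $K\subseteq K'$ in steps. Write $Y:=V\setminus(S\cup K)$. At the start of each step, $\omega_0$ is unexamined inside $Y$, and $\xi$ is unexamined on the edges of $G'$ touching $Y$. We show that while fewer than $t$ edges join $S$ to $K$, each of the first $t$ steps adds such an edge with conditional probability at least $1-\eta/2$. We stop at the first failure.

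For $Q\subseteq V\setminus S$, consider two increasing events for a fresh $p'$-percolation on $G'$. Let $\mathcal S(Q)$ be the event that $Q\cap Y$ is connected inside $Y$ to a neighbour of $S$. Let $\mathcal K(Q)$ be the event that $Q$ is connected to $K$. Write $Q_v$ for the ball of radius $r$ about $v$ in $G'$. If $Q_v$ meets $K$ or contains a neighbour of $S$, one of the two events is certain. Otherwise $Q_v=B_r(v)$, and their union has probability at least $1-\delta$ by hypothesis. By Harris' inequality, one of them always has probability at least $1-\sqrt\delta$. Define
\[
U:=S\cup\{v\in Y:\PP_{p'}(\mathcal S(Q_v))\ge1-\sqrt\delta\}.
\]
The edges leaving $U$ form a cut. Those that start in $S$ end in $K$, so there are fewer than $t$ of them. Each of the others, say $uv$, gives a connected \emph{candidate} set $Q=Q_u\cup Q_v$ with $|Q|\le2b$, for which both $\mathcal S(Q)$ and $\mathcal K(Q)$ have probability at least $1-\sqrt\delta$. Counted with multiplicity, there are more than $m/2$ candidates, and each vertex lies in at most $db$ of them.

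Test up to $k$ candidates, each disjoint from all sets tested so far, until we find one whose internal edges are all open in $\zeta$. Candidates are always available, since previous tests exclude at most $2bkt\cdot db\le m/2$ of them. The search fails with probability at most $\eta/6$. If it finds $Q$, reveal the union $Z$ of the $\omega_0$-clusters of $Q\cap Y$ inside $Y$, and reveal $\xi$ on the edges between $Z$ and $K$.

The set $Z$ contains a neighbour of $S$ except with probability at most $\eta/6$. If $Q$ is disjoint from $K$, then the number $J$ of edges between $Z$ and $K$ satisfies $\EE(1-p')^J\le\sqrt\delta$. By \eqref{eq:thin}, one of these edges is open in $\xi$ except with probability at most $\eta/6$. When none of these failures occurs, we have $Z\subseteq K'$, and we replace $K$ by $K\cup Z$. This adds an edge between $S$ and $K$ and preserves our description of the unexamined edges. The lower bound in \eqref{eq:sandwich} follows. \qed

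\end{document}
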